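\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newcommand{\id}{\mathrm{id}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{The optimal regularity of the entropy of random walks\\ on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an acylindrically hyperbolic group, the asymptotic entropy of an admissible random walk with an exponential moment is a $C^\infty$ function of the step distribution, of Gevrey order $2$. No symmetry is needed, and the order $2$ is optimal even on the free group. On a hyperbolic group, a large enough exponential moment gives analyticity. On a relatively hyperbolic group, analyticity may fail for finitely supported measures.
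\end{abstract}

\section{Introduction}

Consider a probability measure $\mu$ on a countable group $\Gamma$ whose entropy $H(\mu)=-\sum_x\mu(x)\log\mu(x)$ is finite, and write $\mu^n$ for its convolution powers. The \emph{asymptotic entropy} of Avez \cite{avez} is
\[
h(\mu):=\lim_{n\to\infty}\frac1nH(\mu^n).
\]
This paper is about the way $h$ depends on $\mu$.

For nonelementary hyperbolic groups, continuity is due to Erschler and Kaimanovich \cite{EK}. When the support is a fixed finite set, Ledrappier \cite{led} showed that $h$ is Lipschitz. Mathieu \cite{mat} then proved differentiability among symmetric measures and expressed the derivative as a covariance. Finally, Gou\"ezel \cite{gou17} proved analyticity without symmetry. Finite support is essential in his argument, and he suggests in his introduction that an exponential moment of high enough order should suffice.

Much less is known when the support is infinite or the group is only acylindrically hyperbolic. This class contains nonelementary relatively hyperbolic groups, most mapping class groups and $\mathrm{Out}(F_n)$, $n\ge2$. Mathieu and Sisto \cite{MS} obtained Lipschitz continuity and differentiability for symmetric measures under tail assumptions. Choi \cite{choi} obtained continuity with no moment assumption. We know of no general result on a second derivative of $h$ in this setting.

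We prove that $h$ has derivatives of all orders, and that the $k$th one is at most $C^{k+1}(k!)^2$ (Theorem~\ref{th:gevrey}). Mathieu's covariance formula remains true, also for nonsymmetric measures. For hyperbolic groups we prove the extension suggested by Gou\"ezel (Theorem~\ref{th:analytic}). We then show that $(k!)^2$ cannot be replaced by a smaller power of $k!$, and that Gou\"ezel's theorem is false for relatively hyperbolic groups (Theorem~\ref{th:examples}).

Like \cite{mat} and \cite{MS}, we view $h$ as a rate of escape in the Green metric \cite{BHM}. The deviation inequalities used in those papers say that the mean Green distance at time $n$ is $nh+O(1)$. We show that its increments converge to $h$ exponentially fast. This follows from an estimate on cross-ratios of the Green function, which we derive from Fomin's path switching identity \cite{fomin}. On hyperbolic groups, for measures with superexponential tails, such estimates are known as strong Ancona inequalities; see \cite{anc,gou15}. The passage from exponential convergence to regularity uses complex extensions of finite-time approximations, an idea that appears in the work of Han and Marcus on hidden Markov chains \cite{HM}.

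Some questions are left open. We always keep the support fixed, whereas \cite{gou17} lets it vary inside a finite set. We do not study the rate of escape in a word metric. Our finitely supported counterexample is not symmetric and uses infinitely many relations, and we do not know whether either feature is necessary.

\section{Definitions and results}

\subsection{Definitions}

Let $(Y,d)$ be a geodesic space, with Gromov product $(x,y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. We assume that it is $\delta$-hyperbolic:
\begin{equation}\label{eq:hyp}
(x,y)_z\ge\min\{(x,w)_z,(w,y)_z\}-\delta\qquad\text{for all }x,y,z,w\in Y.
\end{equation}
Any geodesic from $x$ to $y$ then passes within $(x,y)_z+2\delta$ of $z$.

An isometric action of $\Gamma$ on $Y$ is \emph{acylindrical} if for every $\eps>0$ there are $R_0$ and $N_0$ such that, given two points at distance at least $R_0$, at most $N_0$ elements of $\Gamma$ move both by at most $\eps$. It is \emph{nonelementary} if $\Gamma$ contains two loxodromic elements with disjoint pairs of fixed points at infinity. A group with a nonelementary acylindrical action is called \emph{acylindrically hyperbolic}. We fix such an action and a point $o\in Y$, and set $|x|:=d(o,xo)$ for $x\in\Gamma$.

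Let $\mu$ be a probability measure on $\Gamma$ with support $S$. We assume that $\mu$ is \emph{admissible}, that is, $S$ generates $\Gamma$ as a semigroup.

\medskip\noindent
\emph{Moment Assumption}: for some $\alpha>0$,
\[
\sum_{a\in S}\mu(a)e^{\alpha|a|}<\infty\qquad\text{and}\qquad\sum_{a\in S}\mu(a)^{1-\alpha}<\infty .
\]
By H\"older's inequality, this holds whenever $\Gamma$ is finitely generated and $\mu$ has some exponential moment in a word metric.
\medskip

For $f$ in the real Banach space $\ell^\infty(S)$, let
\[
\mu_f(a):=\frac{e^{f(a)}\mu(a)}{\sum_{b\in S}e^{f(b)}\mu(b)} .
\]
These measures also satisfy the Moment Assumption. If $S$ is finite, they are all the probability measures with support $S$.

Under $\Pb^f$, the variables $X_1,X_2,\dots$ are independent with law $\mu_f$, and $Z_n:=X_1\cdots X_n$, $Z_0:=\id$. Expectation is denoted by $\E^f$. The Green function is
\[
G_f(x):=\sum_{k\ge0}\mu_f^k(x),\qquad G_f(x,y):=G_f(x^{-1}y).
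\]
The Green distance $d_G(x):=\log G_0(\id)-\log G_0(x)$ is minus the logarithm of the probability that the $\mu$-walk ever hits $x$. Set
\[
a_n(f):=-\E^f[\log G_f(Z_n)].
\]
By \cite{BHM}, the asymptotic entropy of a transient walk with finite entropy on a countable group equals its rate of escape in the Green metric. Thus
\begin{equation}\label{eq:BHM}
h(\mu_f)=\lim_{n\to\infty}a_n(f)/n .
\end{equation}

A $C^\infty$ function is \emph{Gevrey of order $s\ge1$} near a point if, on some neighborhood and for some $C$, its $k$th derivative has norm at most $C^{k+1}(k!)^s$ for all $k$. Order $1$ means analytic.

\subsection{Regularity of $h$}

\begin{theo}\label{th:gevrey}
Let $\Gamma$ be acylindrically hyperbolic, and let $\mu$ be admissible and satisfy the Moment Assumption. Then $f\mapsto h(\mu_f)$ is $C^\infty$ on $\ell^\infty(S)$, and Gevrey of order $2$ near every point.

Moreover, if $\nu\in\ell^\infty(S)$ satisfies $\sum_a\nu(a)\mu(a)=0$ and $M_n:=\sum_{j=1}^n\nu(X_j)$, then
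\begin{equation}\label{eq:der}
\frac{d}{dt}\Big|_{t=0}h(\mu_{t\nu})=\lim_{n\to\infty}\frac1n\E^0[d_G(Z_n)M_n].
\end{equation}
\end{theo}

For $\Gamma$ hyperbolic and symmetric measures with finite support, \eqref{eq:der} is Theorem 2.2 of \cite{mat}.

\begin{theo}\label{th:analytic}
Let $\Gamma$ be a nonelementary hyperbolic group, and let $|\cdot|$ be the word length for a finite symmetric generating set. Let $\mu$ be admissible and set $\kappa:=\max_{|s|=1}d_G(s)$. If $\sum_a\mu(a)e^{\alpha|a|}<\infty$ for some $\alpha>10\kappa$, then $f\mapsto h(\mu_f)$ is analytic near $0$. In particular, it is analytic on all of $\ell^\infty(S)$ if $\mu$ has exponential moments of all orders.
\end{theo}

\begin{theo}\label{th:examples}
\textup{(i)} On the free group $\langle a,b\rangle$, let $\mu_b$ be uniform on $\{b,b^{-1}\}$. There exist a symmetric probability measure $\mu_a$ on $\langle a\rangle$, with an exponential moment and $\mu_a(a)>0$, and $p_0\in(0,1)$, such that $p\mapsto h(p\mu_a+(1-p)\mu_b)$ is not Gevrey of any order $s<2$ near $p_0$.

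\textup{(ii)} There exist a finitely generated group $A$ and a finite symmetric generating set $S$ of $A*\Z$ such that $h$ is not analytic on the set of probability measures with support $S$.
\end{theo}

The group $A*\Z$ is hyperbolic relative to $A$ and acts acylindrically on its Bass--Serre tree. So both functions in Theorem~\ref{th:examples} are $C^\infty$, by Theorem~\ref{th:gevrey}.

\subsection{Heuristics}

The second difference of $a_n$ is the mean of a logarithmic cross-ratio:
\begin{equation}\label{eq:second}
a_{n+1}(f)-2a_n(f)+a_{n-1}(f)=\E^f\Big[\log\frac{G_f(Z_0,Z_n)\,G_f(Z_1,Z_{n+1})}{G_f(Z_0,Z_{n+1})\,G_f(Z_1,Z_n)}\Big].
\end{equation}
Numerator and denominator count pairs of paths. Pairs that meet can be matched by exchanging their tails, so only disjoint pairs matter. Acylindricity forces the two paths to come close in $\Gamma$ a number of times proportional to $n$, and each time they have a chance to meet. Hence \eqref{eq:second} is exponentially small.

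On the other hand, \eqref{eq:second} essentially involves paths with $O(n)$ steps. Their weights cannot cancel under a complex perturbation of $f$ of size $c/n$. So $h$ is a sum of terms of size $e^{-cn}$, the $n$th being holomorphic at scale $1/n$. Its $k$th derivative is then at most of order $k!\sum_n(Cn)^ke^{-cn}$, which is $(k!)^2$ up to an exponential factor.

This bound is attained when two routes to the same point have weights proportional to $e^{nt}$ and $e^{-nt}$, since the Green function then vanishes near $t=i\pi/(2n)$. We create such competing routes with long jumps in Theorem~\ref{th:examples}(i), and with long relators in (ii).

\section{Proofs of Theorems \ref{th:gevrey} and \ref{th:analytic}}

Sections \ref{sec:geo} and \ref{sec:switch} give the cross-ratio estimate, and Section \ref{sec:conv} applies it to \eqref{eq:second}. The two theorems are deduced in Sections \ref{sec:gev} and \ref{sec:ana}.

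Since $(\mu_f)_{f'}=\mu_{f+f'}$, it is enough to work in a small ball $\|f\|\le r$. We decrease $r$ finitely many times. The positive constants $c$ and $C$ may change from line to line. They do not depend on $f$ in this ball, and they remain valid when $r$ is decreased.

\subsection{Geometric input}\label{sec:geo}

Let $R_0>0$ be given by acylindricity for $\eps=16\delta+4$, and set $R:=R_0+12\delta+4$.

A \emph{path} is a sequence $\gamma=(\gamma_0,\dots,\gamma_m)$ in $\Gamma$, $m\ge0$, whose steps $s_j=\gamma_{j-1}^{-1}\gamma_j$ belong to $S$. For a finite set $K\subset S$, let
\[
J_K(\gamma):=\sum_{j:\,s_j\notin K}(|s_j|+2R).
\]
We call $\gamma$ \emph{$(B,K,D)$-tame} if $m\le BD$ and $J_K(\gamma)\le D/10$. This property is preserved when $D$ increases.

\begin{lm}\label{lm:geo}
Given $B$ and $K$, there exist a finite set $\Lambda\subset\Gamma$ and $c>0$ with the following property. Let $\sigma:[0,D]\to Y$ be a geodesic with $D\ge10R$. Let $\gamma,\gamma'$ be $(B,K,D)$-tame paths whose images in $Y$ start at distance less than $D/10$ from $\sigma(0)$ and end at distance less than $D/10$ from $\sigma(D)$. Then $\gamma'_j\in\bigcup_i\gamma_i\Lambda$ for at least $cD$ indices $j$.
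\end{lm}

\begin{proof}
The function $\pi(y):=(y,\sigma(D))_{\sigma(0)}$ is $1$-Lipschitz and $\pi(\sigma(t))=t$. A direct computation gives
\begin{equation}\label{eq:proj}
(y,\sigma(0))_{\sigma(t)}-(y,\sigma(D))_{\sigma(t)}=t-\pi(y).
\end{equation}
For $t\in[D/10,9D/10]$, let $T(t)\ge1$ be the first index $i$ with $\pi(\gamma_io)\ge t$. This interval contains at least $0.7D/R$ consecutive \emph{windows} $[t,t+R]$. The \emph{crossing} of such a window by $\gamma$ is the subpath between the indices $T(t)-1$ and $T(t+R)$.

Put $P_j:=\max_{i\le j}\pi(\gamma_io)$. The $j$th step belongs to the crossing of $[t,t+R]$ only if $P_{j-1}-R<t\le P_j$. Hence it belongs to at most $2+|s_j|/R$ crossings, and at most $0.1D/R$ crossings contain a step outside $K$. Also, at most $0.1D/R$ windows satisfy $T(t+R)-T(t)>10BR$. The same holds for $\gamma'$. So at least $0.3D/R$ windows are \emph{good}, in the sense that both crossings have at most $10BR+1$ steps, all in $K$.

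For each product $u$ of at most $10BR+1$ elements of $K$, choose a geodesic $[o,uo]$. Let $\mathcal N\subset Y$ be a finite set that comes within distance $1$ of every point of these geodesics.

Take a good window $[t,t+R]$, and let $z_1:=\sigma(t+2\delta+1)$ and $z_2:=\sigma(t+R-2\delta-1)$. Let $y=\gamma_io$ and $y'=\gamma_iuo$ be the ends of its crossing by $\gamma$. Then $\pi(y)<t$ and $\pi(y')\ge t+R$. By \eqref{eq:proj}, both $(\sigma(0),y)_{z_k}$ and $(y',\sigma(D))_{z_k}$ exceed $2\delta$ for $k=1,2$. Since $(\sigma(0),\sigma(D))_{z_k}=0$, two applications of \eqref{eq:hyp} give $(y,y')_{z_k}\le2\delta$. Therefore there are $p_1,p_2\in\mathcal N$ with $d(\gamma_ip_k,z_k)\le4\delta+1$.

In the same way, if the crossing by $\gamma'$ starts at $\gamma'_j$, there are $p_1',p_2'\in\mathcal N$ with $d(\gamma'_jp'_k,z_k)\le4\delta+1$. Thus $d(p_1,p_2)\ge R_0$, and $g:=\gamma_i^{-1}\gamma'_j$ satisfies
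\[
d(p_k,gp_k')\le8\delta+2,\qquad k=1,2.
\]
If $g$ and $\tilde g$ both satisfy these inequalities, then $g\tilde g^{-1}$ moves $p_1$ and $p_2$ by at most $16\delta+4$. So each quadruple $(p_1,p_2,p_1',p_2')$ with $d(p_1,p_2)\ge R_0$ allows finitely many $g$. Let $\Lambda$ be the union of these finite sets.

Each good window now provides an index $j$ as required. A given $j$ comes from at most $2+\max_{s\in K}|s|/R$ good windows, and the lemma follows.
\end{proof}

\subsection{Path switching}\label{sec:switch}

The weight of a path is $w_f(\gamma):=\prod_j\mu_f(s_j)$. The paths from $x$ to $y$ have total weight $G_f(x,y)$. Let $Q_{x,y}$ be the probability measure $w_f/G_f(x,y)$ on this set of paths.

\begin{prop}\label{prop:cross}
Given $B$ and $K$, there are $c,C>0$ such that the following holds for $\|f\|\le1$. Let $\sigma$ be a geodesic of length $D\ge10R$. Let $xo,x'o$ be at distance less than $D/10$ from $\sigma(0)$, and let $yo,y'o$ be at distance less than $D/10$ from $\sigma(D)$. Set
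\[
\theta:=Ce^{-cD}+\max_{u\in\{x,x'\},\,v\in\{y,y'\}}Q_{u,v}\big[\gamma\text{ is not $(B,K,D)$-tame}\big].
\]
If $\theta\le1/4$, then
\[
\Big|\log\frac{G_f(x,y)G_f(x',y')}{G_f(x,y')G_f(x',y)}\Big|\le4\theta .
\]
\end{prop}

\begin{proof}
\emph{Step 1}: we recall the $2\times2$ case of Fomin's identity \cite{fomin}, with its proof.

The loop erasure $L(\gamma)=(v_0,v_1,\dots)$ of a path is defined by $v_i=\gamma_{t_i}$, where $t_0=0$ and $t_{i+1}-1$ is the time of the last visit to $v_i$. The construction stops when this last visit is the end of $\gamma$. The path $L(\gamma)$ has the same endpoints as $\gamma$, and its steps form a subsequence of those of $\gamma$. So it is tame if $\gamma$ is.

Suppose that $\gamma'$ meets $L(\gamma)$, and let $i$ be the smallest index such that $\gamma'$ visits $v_i$. Exchange the part of $\gamma$ after time $t_i$ with the part of $\gamma'$ after its first visit to $v_i$. Both parts avoid $v_0,\dots,v_{i-1}$. Therefore the times $t_0,\dots,t_i$, the index $i$ and the time of that first visit are the same for the new pair. The operation is thus an involution. It preserves the product of the weights and exchanges the final points. Hence
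\begin{equation}\label{eq:fomin}
G_f(x,y)G_f(x',y')(1-q)=G_f(x,y')G_f(x',y)(1-q'),
\end{equation}
where $q$ and $q'$ are the probabilities that $\gamma'$ avoids $L(\gamma)$ under $Q_{x,y}\otimes Q_{x',y'}$ and $Q_{x,y'}\otimes Q_{x',y}$, respectively.

\emph{Step 2}: it remains to show that $q,q'\le2\theta$. We treat $q$; the argument for $q'$ is identical.

Let $\Lambda$ be as in Lemma~\ref{lm:geo}. By admissibility, there are $l\ge1$ and $p\in(0,1)$ such that every element of $\Lambda\cup\Lambda^{-1}$ is reached from $\id$ by a path with at most $l$ steps and weight at least $p$, for all $\|f\|\le1$.

Fix a tame $\gamma$ and let $V$ be the set of points of $L(\gamma)$. Under $Q_{x',y'}$, given an initial segment ending at $z$, the rest of the path has law $Q_{z,y'}$. Suppose $z\in v\Lambda$ with $v\in V$. Then $G_f(v,y')\ge pG_f(z,y')$, so the rest of the path reaches $v$ within $l$ steps with probability at least
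\[
p\,G_f(v,y')/G_f(z,y')\ge p^2 .
\]
Apply this at every $l$th visit to $V\Lambda$. The probability of visiting $V\Lambda$ at least $k$ times without hitting $V$ is then at most $(1-p^2)^{\lfloor k/l\rfloor-1}$. By Lemma~\ref{lm:geo} applied to $L(\gamma)$ and $\gamma'$, a tame $\gamma'$ makes at least $cD$ such visits. Adding the probabilities that $\gamma$ or $\gamma'$ is not tame gives $q\le2\theta$.
\end{proof}

\subsection{Exponential convergence}\label{sec:conv}

The group $\Gamma$ contains a free subgroup $\langle g_1,g_2\rangle$. For a suitable $k$, the support of $\mu^k$ contains $\id$ and positive powers of $g_1$ and $g_2$. By Kesten's criterion (see \cite[Section 12]{woess}), convolution by $\mu^k$ has norm less than $1$ on $\ell^2(\Gamma)$. Since $\mu_f\le e^{2\|f\|}\mu$, there is $\rho<1$ such that, for $r$ small and $\|f\|\le r$,
\begin{equation}\label{eq:rho}
\mu_f^k(x)\le C\rho^k\qquad\text{for all }k\ge0,\ x\in\Gamma .
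\end{equation}
This controls long paths. The next lemma controls long steps.

\begin{lm}\label{lm:jumps}
Assume that $\sum_a\mu(a)e^{\alpha|a|}<\infty$. Let $B>0$ and $0<\beta<\alpha/10$. There are $K$, $r$ and $C$ such that, for $\|f\|\le r$ and $D>0$, the paths from $\id$ with at most $BD$ steps and $J_K>D/10$ have total weight at most $Ce^{-\beta D}$.
\end{lm}

\begin{proof}
By the exponential Markov inequality, this weight is at most
\[
(BD+1)\,e^{-\alpha D/10}\,e^{2rBD}\Big(1+\sum_{a\notin K}\mu(a)e^{\alpha(|a|+2R)}\Big)^{BD}.
\]
Take $K$ large and $r$ small.
\end{proof}

\begin{prop}\label{prop:conv}
There are $r,c,C>0$ and an integer $b\ge1$ such that, with
\[
G_{f,n}:=\sum_{k\le bn}\mu_f^k,\qquad\tilde a_n(f):=-\E^f[\log G_{f,n}(Z_n)],
\]
we have, for $\|f\|\le r$ and $n\ge1$,
\begin{align}
|a_{n+1}(f)-2a_n(f)+a_{n-1}(f)|&\le Ce^{-cn},\label{eq:conv1}\\
0\le\tilde a_n(f)-a_n(f)&\le Ce^{-cn}.\label{eq:conv2}
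\end{align}
\end{prop}

\begin{proof}
Call a sequence of events \emph{rare} if their $\Pb^f$-probabilities are at most $Ce^{-cn}$. Let $I_n:=-\sum_{j\le n+1}\log\mu_f(X_j)$. By the Moment Assumption, $\E^f[I_n^2]\le Cn^2$, and $\{I_n>C_0n\}$ is rare for some $C_0$. For $0\le i\le j\le n+1$,
\begin{equation}\label{eq:lower}
e^{-I_n}\le\mu_f^{j-i}(Z_i^{-1}Z_j)\le G_f(Z_i,Z_j)\le C .
\end{equation}
Thus $\log G_f(Z_i,Z_j)$ and $\log G_{f,n}(Z_n)$ are $O(n)$ in $L^2$. By the Cauchy--Schwarz inequality, rare events contribute exponentially little to the expectations we have to estimate.

Choose $b$ with $\rho^be^{C_0}<1$. On $\{I_n\le C_0n\}$, \eqref{eq:rho} and \eqref{eq:lower} give
\begin{equation}\label{eq:long}
Q_{Z_i,Z_j}[\gamma\text{ has more than $bn$ steps}]\le Ce^{-cn}.
\end{equation}
For $i=0$ and $j=n$ the left side is $1-G_{f,n}(Z_n)/G_f(Z_n)$. This proves \eqref{eq:conv2}.

A nonelementary random walk on a hyperbolic space satisfies $\Pb^0[|Z_n|\le\ell n]\le Ce^{-cn}$ for some $\ell>0$; see \cite[Theorem 1.1]{gou22}, and \cite{MS} for the acylindrical case. On the first $n$ steps $\Pb^f\le e^{2rn}\Pb^0$, so this event is rare when $r$ is small. The event $\{\max(|X_1|,|X_{n+1}|)\ge\ell n/10\}$ is rare too.

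Let $B:=b/\ell$ and take $K$ from Lemma~\ref{lm:jumps}. Let $\mathcal B$ be the set of paths with at most $bn$ steps and $J_K>\ell n/10$. Since $\mu_f^{j-i}\le G_f$,
\[
\E^f\big[Q_{Z_i,Z_j}[\mathcal B]\big]=\sum_y\frac{\mu_f^{j-i}(y)}{G_f(y)}\sum_{\gamma\in\mathcal B,\ \gamma:\,\id\to y}w_f(\gamma)\le Ce^{-cn}.
\]
Combine this with Markov's inequality and \eqref{eq:long}. Outside a rare event, for $i\in\{0,1\}$ and $j\in\{n,n+1\}$, the paths that are not $(B,K,\ell n)$-tame have $Q_{Z_i,Z_j}$-measure at most $Ce^{-cn}$.

Outside a rare event and for $n$ large, Proposition~\ref{prop:cross} therefore applies to a geodesic from $o$ to $Z_no$, whose length is $D\ge\ell n$. It bounds the logarithm in \eqref{eq:second} by $Ce^{-cn}$. This proves \eqref{eq:conv1}.
\end{proof}

\subsection{Proof of Theorem \ref{th:gevrey}}\label{sec:gev}

We use the following form of the two-constants theorem \cite[Section 4.3]{ransford}.

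\begin{lm}\label{lm:two}
Let $u$ be holomorphic on the ball $\|f\|<s$ of the complex space $\ell^\infty(S;\mathbb C)$. Suppose that $|u|\le M$ on this ball and that $|u|\le m\le M$ at its real points. Then $|u|\le\sqrt{mM}$ for $\|f\|\le s/6$.
\end{lm}

\begin{proof}
In a half of the unit disc, the harmonic measure of the circular arc seen from $z$ is at most $(4/\pi)\arctan|z|$. This is less than $1/2$ for $|z|\le1/3$. Write $f=f_1+if_2$ with $f_1,f_2$ real and $f_2\ne0$. Apply the two-constants theorem to $z\mapsto u(f_1+zsf_2/(2\|f_2\|))$ at the point $z=2i\|f_2\|/s$.
\end{proof}

Set $h_n:=\tilde a_{n+1}-\tilde a_n$ and $u_n:=h_{n+1}-h_n$. By Proposition~\ref{prop:conv} and \eqref{eq:BHM},
\begin{equation}\label{eq:series}
h(\mu_f)=h_1(f)+\sum_{n\ge1}u_n(f),\qquad|u_n(f)|\le Ce^{-cn}\qquad(\|f\|\le r).
\end{equation}

Fix a real $f$ with $\|f\|<r/2$. Let $f'$ be complex with $\|f'\|<c_1/n$, where $c_1\le r/2$ is a small constant. Every path with at most $b(n+2)$ steps satisfies $|w_{f+f'}(\gamma)/w_f(\gamma)-1|\le1/2$. By convexity, the same bound holds for sums of such weights, in particular for $\mu^m_{f+f'}(x)$ and $G_{f+f',m}(x)$ when $m\le n+2$ and $\mu^m(x)>0$. Using the principal logarithm, the series
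\[
\tilde a_m(f+f')=-\sum_{x:\,\mu^m(x)>0}\mu^m_{f+f'}(x)\log G_{f+f',m}(x)
\]
therefore converges uniformly in $f'$. Its sum is holomorphic and bounded by $Cn$.

Lemma~\ref{lm:two} and \eqref{eq:series} now give $|u_n(f+f')|\le Ce^{-cn}$ for all complex $f'$ with $\|f'\|\le c_1/(6n)$. We apply Cauchy's estimates on complex lines, and then polarization, which costs a factor $k^k/k!\le e^k$. This gives
\[
\sum_{n\ge1}\|D^ku_n(f)\|\le C\,k!\sum_{n\ge1}(6en/c_1)^ke^{-cn}\le C_1^{k+1}(k!)^2 .
\]
The function $h_1$ is analytic for the same reason. So \eqref{eq:series} can be differentiated term by term any number of times, and the first assertion follows.

In particular $Dh_n(0)\nu$ converges to the left side of \eqref{eq:der}. By Ces\`aro's lemma, so does $n^{-1}D\tilde a_n(0)\nu$. Now
\[
D\tilde a_n(0)\nu=-\E^0[M_n\log G_{0,n}(Z_n)]-\sum_x\frac{\mu^n(x)}{G_{0,n}(x)}\sum_{k\le bn}\E^0[M_k;Z_k=x].
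\]
The first term is $\E^0[d_G(Z_n)M_n]+o(1)$, by \eqref{eq:conv2} and because $\E^0[M_n]=0$ and $|M_n|\le n\|\nu\|$. In the second term, split according to whether $|M_k|\le n^{2/3}$, and use $\mu^n\le G_{0,n}$. Its modulus is at most
\[
n^{2/3}+\sum_{k\le bn}\E^0\big[|M_k|;|M_k|>n^{2/3}\big],
\]
which is $o(n)$ by Hoeffding's inequality. This proves \eqref{eq:der}.\qed

\subsection{Proof of Theorem \ref{th:analytic}}\label{sec:ana}

Here $Y$ is the Cayley graph and $o=\id$. We show that $G_f(x)$ does not vanish on a complex ball independent of $x$.

For a geodesic word $x$, let $x'$, $x''$ and $x^\circ$ be the words obtained by deleting the last letter, the first letter, and both. When $n=|x|\ge2$, put
\[
\Delta_f(x):=G_f(x)G_f(x^\circ)-G_f(x')G_f(x'').
\]
By admissibility, the values of $G_0$ at $x,x',x'',x^\circ$ agree up to bounded factors.

\emph{Step 1}: a bound on $\Delta_f$. Choose $\kappa<\kappa'<\beta<\alpha/10$. Hitting probabilities are supermultiplicative. Being sums of path weights, they are also lower semicontinuous in $f$. So $G_f(y)\ge e^{-\kappa'|y|}$ for all $y$ and all real $\|f\|\le r$, if $r$ is small.

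Take $B$ with $\rho^B\le e^{-\beta}$, and $K$ from Lemma~\ref{lm:jumps}. Between two points at distance at most $n$, a path fails to be $(B,K,n)$-tame with probability at most $Ce^{-(\beta-\kappa')n}$. Proposition~\ref{prop:cross}, applied to the first two and last two vertices of the geodesic $x$, gives
\begin{equation}\label{eq:det1}
|\Delta_f(x)|\le Ce^{-cn}G_f(x')G_f(x'')\qquad(f\text{ real},\ \|f\|\le r).
\end{equation}

For complex $\|f\|\le r$ with $r$ small, we have $|\mu_f|\le e^{3r}\mu$, and $G_f(y)$ is holomorphic by \eqref{eq:rho}. Splitting its series at $k=Bn$ gives $|G_f(y)|\le Ce^{3rBn}G_0(y)$ for $|y|\le n$. Hence $|\Delta_f(x)|/G_0(x)^2$ is at most $Ce^{6rBn}$ on the complex ball, and at most $Ce^{(6rB-c)n}$ at its real points by \eqref{eq:det1}. Take $r<c/(12B)$. Lemma~\ref{lm:two} provides $\eps\in(0,1)$ such that
\begin{equation}\label{eq:det2}
|\Delta_f(x)|\le Ce^{-4\eps n}G_0(x)^2\qquad(f\text{ complex},\ \|f\|\le r/6).
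\end{equation}

\emph{Step 2}: absence of zeros. Let $v_f:=G_f/G_0$. We claim that there are $C_2$, $n_0$ and $r'\le r/6$ such that, for complex $\|f\|\le r'$, we have $|v_f(\id)-1|\le1/2$ and, for every nonempty geodesic word $x$,
\begin{equation}\label{eq:ind}
v_f(x)=v_f(x')e^{\zeta}\quad\text{with}\quad|\zeta|\le\frac\eps2+\sum_{n_0<j\le|x|}C_2e^{-2\eps j}\le\eps .
\end{equation}
Suppose this holds for words shorter than $x$, and that $n=|x|>n_0$. Then $|v_f(x')|$ and $|v_f(x'')|$ are at least $e^{-\eps n}/2$. By \eqref{eq:det2}, the quantity $\eta_f:=\Delta_f(x)/(G_f(x')G_f(x''))$ is at most $Ce^{-2\eps n}$ in modulus, with $C$ independent of $n_0$ and $r'$. Moreover,
\[
\frac{v_f(x)}{v_f(x')}=\frac{v_f(x'')}{v_f(x^\circ)}\cdot\frac{1+\eta_f}{1+\eta_0}.
\]
This gives \eqref{eq:ind} for $x$, with $C_2=4C$, provided $n_0$ is so large that $\sum_{j>n_0}C_2e^{-2\eps j}\le\eps/2$. Having fixed $n_0$, we choose $r'$ so that the claim holds for the finitely many words of length at most $n_0$. The claim follows by induction.

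\emph{Step 3}: conclusion. Summing principal logarithms along a geodesic word, we obtain a holomorphic branch of $\log v_f(x)$ that is real for real $f$ and bounded by $1+|x|$. Thus
\[
a_n(f)=-\sum_x\mu_f^n(x)\big(\log G_0(x)+\log v_f(x)\big)
\]
extends holomorphically to $\|f\|<r'$, where it is bounded by $C(n+1)e^{3r'n}$. Decrease $r'$ so that $3r'$ is less than the exponent $c$ of \eqref{eq:conv1}. By Lemma~\ref{lm:two}, the series
\[
h(\mu_f)=a_1(f)-a_0(f)+\sum_{n\ge1}\big(a_{n+1}(f)-2a_n(f)+a_{n-1}(f)\big)
\]
converges uniformly on the complex ball of radius $r'/6$. Its sum is holomorphic there.\qed

\section{Proof of Theorem \ref{th:examples}}

Throughout this section,
\[
\phi(u):=-u\log u,\qquad\psi(u,v):=\phi(u)+\phi(v)-\phi(u+v)=(u+v)\log\Big(1+\frac uv\Big)-u\log\frac uv .
\]
The function $\psi$ is nonnegative, symmetric and homogeneous of degree one.

\subsection{Free products}

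Let $A$ be a nontrivial countable group. Let $m$ be a measure on $A$ of mass less than $1$, whose support is symmetric and generates $A$, and such that $-\sum_km(k)\log(m(k)m(k^{-1}))<\infty$. For a bounded function $\chi$ and $t$ near $0$, set
\[
m_t:=e^{t\chi}m,\qquad g_t:=\sum_{k\ge0}m_t^k,\qquad\Phi(t):=\sum_{x\in A}\phi(g_t(x)).
\]
Let $\varpi$ be the uniform measure on the two generators of $\Z$. The next lemma is a version of the classical formulas for free products; see \cite[Section 9]{woess} for the Green function and \cite{gilch} for the entropy.

\begin{lm}\label{lm:free}
There are analytic functions $p(t)\in(0,1)$, $\alpha(t)$ and $\beta(t)>0$ near $0$ such that the measure $\mu_t:=p(t)\,m_t/m_t(A)+(1-p(t))\varpi$ on $A*\Z$ satisfies $h(\mu_t)=\alpha(t)+\beta(t)\Phi(t)$.
\end{lm}

\begin{proof}
Fix $t$. On $A_1:=A$ consider $\nu_1:=m_t$, of mass $\xi_1$. On $A_2:=\Z$ consider $\nu_2:=\xi_2\varpi$. Let $R_i:=\sum_k\nu_i^k$ and $e_i:=R_i(\id)$. Then $R_2(n)=(1-\xi_2^2)^{-1/2}\vartheta^{|n|}$ with $\vartheta=(1-\sqrt{1-\xi_2^2})/\xi_2$. We have $(1-\xi_1)e_1\in(0,1)$ and $(1-\xi_2)e_2=\sqrt{(1-\xi_2)/(1+\xi_2)}$. So there is a unique $\xi_2\in(0,1)$, analytic in $t$, with
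\[
(1-\xi_1)e_1+(1-\xi_2)e_2=1 .
\]
Put $E:=e_1+e_2-1$. Then $\mu_t:=(e_1\nu_1+e_2\nu_2)/E$ is a probability measure of the stated form.

Let $F(x)$ be the product of $R_i(y)/e_i$ over the syllables $y\in A_i$ of the normal form of $x$. Let $\pi_i(x)$ be the first syllable of $x$ if it lies in $A_i$, and $\id$ otherwise. From $\nu_i*R_i=R_i-\delta_\id$ we get
\[
e_i(\nu_i*F)(x)=(e_i-\mathbf 1_{\pi_i(x)=\id})F(x),
\]
and hence $F-\mu_t*F=\delta_\id/E$. Also $F$ vanishes at infinity, because $R_i$ is summable and $R_i(y)\le\xi_ie_i$ for $y\neq\id$. Iterating the last identity shows that $EF$ is the Green function of $\mu_t$.

The walk thus visits $A_i$ finitely often, and $\pi_i(Z_n)$ is eventually equal to the last point of $A_i$ visited. The law of this point is proportional to the Green function, so it is $(1-\xi_i)R_i$.

Let $X$ be an independent step. Then $Z_{n+1}$ has the law of $XZ_n$. If $X=k\in A_i$ and $\pi_i(Z_n)=y$, then $F(Z_n)/F(XZ_n)=R_i(y)/R_i(ky)$, which lies between $\nu_i(k^{-1})$ and $1/\nu_i(k)$. By \eqref{eq:BHM} and dominated convergence,
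\begin{align*}
h(\mu_t)&=\sum_{i=1}^2\frac{e_i(1-\xi_i)}E\sum_{k,y}\nu_i(k)R_i(y)\log\frac{R_i(y)}{R_i(ky)}\\
&=\sum_{i=1}^2\frac{e_i(1-\xi_i)}E\Big(\log e_i+(1-\xi_i)\sum_y\phi(R_i(y))\Big).
\end{align*}
Every quantity in the last line is analytic in $t$, except possibly $\sum_y\phi(R_1(y))=\Phi(t)$.
\end{proof}

\subsection{Long jumps: proof of (i)}

Take $A=\Z$ and $\chi=1$, so that $m_t/m_t(A)$ does not depend on $t$. Gevrey classes are stable under composition with analytic maps and multiplication by analytic functions. By Lemma~\ref{lm:free}, it suffices to find a suitable $m$ for which $\Phi=\Phi_m$ is not Gevrey of any order $s<2$ near $0$.

Write $\|m\|_*:=\sum_k|m(k)|2^{|k|}$. Let $\mathcal M$ be the set of symmetric measures on $\Z\setminus\{0\}$ with $m(1)>0$ and $\|m\|_*\le1/2$. For $m\in\mathcal M$ and $|t|\le1/2$,
\begin{equation}\label{eq:tail}
g_t(x)\le6\cdot2^{-|x|}.
\end{equation}
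Hence $m\mapsto\Phi_m$ is continuous from $(\mathcal M,\|\cdot\|_*)$ to $C([-1/2,1/2])$.

\begin{lm}\label{lm:step}
Let $m\in\mathcal M$ have finite support and $\|m\|_*<1/2$. There are constants $\eps,L>0$ and finitely supported symmetric measures $m^{[n]}\ge m$ with $\|m^{[n]}-m\|_*\to0$ such that, for all large $n$, no polynomial of degree at most $\eps n$ approximates $\Phi_{m^{[n]}}$ within $e^{-Ln}$ on $[-L/n,L/n]$.
\end{lm}

\begin{proof}
Let $\hat m(z):=\sum_km(k)z^k$, and let $\lambda(t)\in(0,1)$ solve $e^t\hat m(\lambda(t))=1$. Then $\lambda:=\lambda(0)<1/2$ and $b:=\lambda'(0)/\lambda>0$. Since $m(1)>0$, the only zero of $1-\hat m$ in $\lambda\le|z|\le1$ is the simple zero $\lambda$. By Fourier inversion and the residue theorem, uniformly for complex $t$ near $0$ and $x\ge0$,
\begin{equation}\label{eq:asym}
g_t(x)=\lambda(t)^x\big(c_0(t)+O(e^{-cx})\big),\qquad g_t*g_t(x)=\lambda(t)^x\big(c_1(t)x+c_2(t)+O(e^{-cx})\big).
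\end{equation}
Here the $c_i$ are holomorphic and $c_0(0),c_1(0)>0$. On a fixed disc around $0$, both functions therefore decay exponentially in $x$ and have holomorphic logarithms that are $O(1+|x|)$.

Fix an integer $M\ge3$ with $\lambda^{M-1}2^{M+1}<1$. Set
\[
N:=(M+1)n,\qquad\eta:=\frac{g_0(Mn)}{g_0*g_0(n)}\asymp\frac{\lambda^{(M-1)n}}n,\qquad m^{[n]}:=m+\eta(\delta_N+\delta_{-N}).
\]
Then $\|m^{[n]}-m\|_*\to0$. We use the variable $\tau:=(M-1)bnt$ and the interval $I:=\{-1/2\le\tau\le1/2\}$.

\emph{Step 1}: the main term. Call a quantity \emph{negligible} if it is $O(\lambda^{Mn}e^{-cn})$ on $I$ for some $c>0$. On bounded sets $\phi$ has modulus of continuity $O(u\log(1/u))$, so a negligible change of its argument has a negligible effect. By \eqref{eq:tail}, all sums below may be restricted to $O(n)$ terms.

For $x\ge0$, let $q_t(x):=e^t\eta\,g_t*g_t(x-N)$. Expand the Green function of $e^tm^{[n]}$ in powers of $\eta$. The terms of order at least $2$ sum to $O(\eta^2)$, which is negligible. So is the term with a single jump $-N$. Up to a negligible error, this Green function at $x$ thus equals $g_t(x)+q_t(x)$.

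Moreover, $g_t(x)$ is negligible for $x>Mn+n/2$, and $q_t(x)$ is negligible for $x<Mn-n/2$. By the symmetry $x\mapsto-x$, we obtain, up to a negligible error,
\begin{equation}\label{eq:main}
\Phi_{m^{[n]}}(t)=\Phi_m(t)+2\sum_{y\in\Z}\phi\big(e^t\eta\,g_t*g_t(y)\big)-2g_0(Mn)\,W_n(\tau),
\end{equation}
where
\[
W_n:=\sum_{|j|\le n/2}\psi(P_j,Q_j),\qquad P_j:=\frac{g_t(Mn+j)}{g_0(Mn)},\qquad Q_j:=\frac{q_t(Mn+j)}{g_0(Mn)} .
\]
The first two terms on the right of \eqref{eq:main} are holomorphic in $t$ on a fixed disc, with a bound independent of $n$. For any fixed $\eps>0$, their Taylor polynomials of degree $\lfloor\eps n\rfloor$ approximate them on $I$ with a superexponentially small error.

\emph{Step 2}: a branch point of $W_n$. Let $U:=\{|\mathrm{Re}\,\tau|<1,\ |\mathrm{Im}\,\tau|<2\pi\}$. By \eqref{eq:asym}, uniformly for $\tau\in U$ and $|j|\le n/2$ as $n\to\infty$,
\[
|P_j|\le C\lambda^j,\qquad|Q_j|\le C\lambda^{-j},\qquad\theta_j:=\log(P_j/Q_j)=2j\log\lambda+\tau+o(1)(1+|j|).
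\]
Since $\lambda<1/2$, for large $n$ and $j\ge1$ we have $\mathrm{Re}\,\theta_j\le-j/4$. So
\[
\psi(P_j,Q_j)=(P_j+Q_j)\log(1+e^{\theta_j})-P_j\theta_j
\]
is holomorphic on $U$ and bounded by $Cj\lambda^j$. The case $j\le-1$ is symmetric. The sum over $j\ne0$ is therefore holomorphic on $U$ and bounded uniformly in $n$.

For $j=0$, we have $\theta_0\to\tau$ and $Q_0\to e^{\tau/(M-1)}$ uniformly on $U$. Let $\tau_*:=3\pi i/2$. Fix thin simply connected neighborhoods $V_\pm\subset U$ of the union of $I$ with the polygonal path through $\pm\frac12$, $\pm\frac12+\tau_*$ and $\tau_*$, whose closures avoid $i\pi$ and $-i\pi$. For large $n$, the function $W_n$ has uniformly bounded holomorphic continuations $W_n^\pm$ to $V_\pm$. The two paths enclose exactly one zero of $1+e^{\theta_0}$, near $i\pi$, and it is simple. Hence
\begin{equation}\label{eq:mono}
|W_n^+(\tau_*)-W_n^-(\tau_*)|=2\pi|P_0+Q_0|(\tau_*)\longrightarrow2\pi\sqrt2 .
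\end{equation}

\emph{Step 3}: conclusion. Suppose that a polynomial of degree at most $\eps n$ approximates $\Phi_{m^{[n]}}$ within $\lambda^{(M+1)n}$ on $I$. By Step 1, for large $n$ there is a polynomial $\Pi$ of degree at most $\eps n$ with $|W_n-\Pi|\le e^{-cn}$ on $I$, where $c$ does not depend on $\eps$.

In particular $\Pi$ is bounded on $I$. Bernstein's inequality \cite[Section 5.5]{ransford} gives $|\Pi|\le CC_3^{\eps n}$ on $U$, with $C_3$ an absolute constant. The two-constants theorem in $V_\pm\setminus I$ gives
\[
|W_n^\pm(\tau_*)-\Pi(\tau_*)|\le Ce^{-\omega cn}C_3^{\eps n},
\]
where $\omega>0$ depends only on $V_\pm$. For $\eps$ small and $n$ large, this contradicts \eqref{eq:mono}. The lemma follows for any large enough $L$.
\end{proof}

We now iterate the lemma. Start with $m^{(1)}:=(\delta_1+\delta_{-1})/16$. For $j\ge2$, apply Lemma~\ref{lm:step} to $m^{(j-1)}$, with constants $\eps_j$ and $L_j$. Let $m^{(j)}$ be the measure it provides for an integer $n_j$ so large that its conclusion holds, that $\|m^{(j)}\|_*<1/2$, that $L_j/n_j\le1/j$, and that
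\begin{gather}
j^{k+1}(k!)^{1-1/j}(L_j/n_j)^k\le\tfrac12e^{-L_jn_j}\quad\text{for }k=\lfloor\eps_jn_j\rfloor+1,\label{eq:choice1}\\
\|\Phi_{m^{(j)}}-\Phi_{m^{(j-1)}}\|_\infty\le2^{-j}e^{-L_in_i}\quad\text{for }2\le i<j.\label{eq:choice2}
\end{gather}
Condition \eqref{eq:choice1} can be met because its left side is $\exp(-(\eps_j/j)n_j\log n_j+O(n_j))$.

The measures $m^{(j)}$ increase to some $m\in\mathcal M$. Suppose that $\Phi_m$ is Gevrey of order $s<2$ near $0$. Then, for some large $j$ and all $k$, we have $|\Phi_m^{(k)}|\le j^{k+1}(k!)^{2-1/j}$ on $[-1/j,1/j]$. By \eqref{eq:choice1} and \eqref{eq:choice2}, the Taylor polynomial of $\Phi_m$ of degree $\lfloor\eps_jn_j\rfloor$ approximates $\Phi_{m^{(j)}}$ within $e^{-L_jn_j}$ on $[-L_j/n_j,L_j/n_j]$. This contradicts Lemma~\ref{lm:step} and proves (i).\qed

\subsection{Long relators: proof of (ii)}

In the free group on $a_1,a_2,b_1,b_2$, let $n_j:=10^4\,2^j$ for $j\ge1$, and
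\[
u_j:=\prod_{i=n_j+1}^{2n_j}a_1^ia_2,\qquad v_j:=\prod_{i=n_j+1}^{2n_j}b_1^ib_2,\qquad r_j:=u_jv_j^{-1}.
\]
The words $u_j$ and $v_j$ have the same length $N_j\ge n_j^2$. For a set $J$ of positive integers, let $A_J$ be the quotient by the relators $r_j$, $j\in J$.

A piece cannot contain $(a_2a_1^ia_2)^{\pm1}$ or $(b_2b_1^ib_2)^{\pm1}$, so the pieces of $r_j$ have length at most $10n_j$. These presentations therefore satisfy the small cancellation condition $C'(1/1000)$. For finite $J$ we use the following standard consequences; see \cite[Theorem 1, Remark 2 and Section 3]{oll}. The group $A_J$ is hyperbolic, the cycle of each relator embeds isometrically in its Cayley graph, and every reduced van Kampen diagram satisfies
\begin{equation}\label{eq:iso}
\text{boundary length}\ \ge\ 0.994\times(\text{sum of the perimeters of the cells}).
\end{equation}

Fix $\xi>0$ so small that $(16\xi)^{1.01}\le e^{-2}\xi$. Let $m$ give mass $\xi$ to each of the four generators and mass $\xi^{10}$ to each of their inverses. Let $\chi$ be the homomorphism from the free group to $\Z$ with $\chi(a_i)=1$ and $\chi(b_i)=-1$. Its values on the eight letters define $m_t=e^{t\chi}m$ on each $A_J$. Let $\Phi_J$ be the associated function. It is even, by the symmetry $a_i\leftrightarrow b_i$. For $|t|\le1/2$,
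\begin{equation}\label{eq:mass}
m_t(A_J)\le16\xi,\qquad g_t(x)\ge(\xi^{10}/2)^{|x|},
\end{equation}
where $|x|$ is now the word length in $A_J$.

\begin{lm}\label{lm:corner}
Fix a finite $J$, and let $g_t$ be the Green function of $m_t$ on $A_J$. For $j$ large, write $u,v,N$ for $u_j,v_j,N_j$, and let $D_j:=\Phi_J-\Phi_{J\cup\{j\}}$. Then
\[
D_j(0)\ge g_0(u)\ge\xi^N\qquad\text{and}\qquad0\le D_j(t)\le CN^3g_0(u)e^{-0.4Nt}\quad(0\le t\le1/2),
\]
where $C$ depends on $J$ and $t$ but not on $j$.
\end{lm}

\begin{proof}
Subwords of $\cdots r_jr_j\cdots$ of length $N$ are geodesic in $A_{J\cup\{j\}}$, hence in $A_J$. By the local-to-global principle \cite[III.H.1.13]{BH}, this bi-infinite word labels a $(1+o(1),C)$-quasigeodesic of $A_J$ as $j\to\infty$. In particular $u\ne v$ in $A_J$.

Summing over the fibers $\mathcal F$ of $A_J\to A_{J\cup\{j\}}$, we have
\[
D_j(t)=\sum_{\mathcal F}\Big(\sum_{x\in\mathcal F}\phi(g_t(x))-\phi\Big(\sum_{x\in\mathcal F}g_t(x)\Big)\Big).
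\]
All terms are nonnegative. Since $g_0(u)=g_0(v)$, the fiber of $u$ contributes at least $\psi(g_0(u),g_0(v))=2g_0(u)\log2$ at $t=0$. This gives the lower bounds. For the upper bound, fix $t$ and write $g=g_t$.

\emph{Step 1}: reduction to pairs. Call $\{x,x'\}$ a \emph{collision} if $x\neq x'$ lie in the same fiber and $|x|,|x'|\le1.01N$. In each fiber that meets the ball of radius $1.01N$, select a point of that intersection where $g$ is largest. Since $\phi'\ge-2$ on $(0,2]$, $D_j(t)$ is at most the sum of $\phi(g(x))+2g(x)$ over the unselected points. By \eqref{eq:mass}, each term is at most $C(1+|x|)g(x)$, and
\begin{equation}\label{eq:pairs}
D_j(t)\le CN\sum_{\text{collisions}}\min(g(x),g(x'))+CNe^{-2N}\xi^N .
\end{equation}

\emph{Step 2}: reduction to arcs of the relator. We use Ancona's inequality \cite{anc}, \cite[Section 27]{woess}. For a finitely supported admissible measure of mass less than $1$ on a hyperbolic group, it states that $g(xy)\le Cg(x)g(y)$ whenever $x$ lies within a given distance of a geodesic from $\id$ to $xy$.

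Let $\{x,x'\}$ be a collision. By \eqref{eq:iso}, a reduced diagram for $x'x^{-1}$ over $J\cup\{j\}$ has exactly one $r_j$-cell. After possibly exchanging $x$ and $x'$, we thus have $x'=wr_jw^{-1}x$ in $A_J$ for some $w$. Let $(y_k)_{k\in\Z}$ be the quasigeodesic through $y_0=w$ labeled by $\cdots r_jr_j\cdots$, so that $wr_jw^{-1}y_k=y_{k+2N}$.

Let $y_l$ and $y_k$ be points of this line nearest to $\id$ and to $x$. Then $y_{k+2N}$ is nearest to $x'$. Nearest point projection increases distances by at most an additive constant, so $|l-k|$ and $|k+2N-l|$ are at most $1.02N$. Hence $l-k$ and $k+2N-l$ are both at least $0.98N$. As the projections are far apart, a geodesic from $\id$ to $x$ passes at bounded distance from $y_l$ and then from $y_k$. The same holds for $x'$ with $y_{k+2N}$. Therefore
\[
g(x)\le Cg(y)g(z)g(y'),\qquad g(x')\le Cg(y)g(z')g(y'),
\]
where $y=y_l$, $y'=y_k^{-1}x$, $z=y_l^{-1}y_k$ and $z'=y_l^{-1}y_{k+2N}$.

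The words $z$ and $z'$ label complementary arcs of the relator cycle with the same origin. There are at most $4N^2$ such pairs. The collision is determined by $(y,z,z',y')$, and $\sum_yg(y)\le2$. So the sum in \eqref{eq:pairs} is at most $CN^2\max_{z,z'}\min(g(z),g(z'))$.

\emph{Step 3}: comparison with $u$ and $v$. The arc $z'$ consists of at most three subwords of $u$ and of $v^{-1}$. Say that it has $N-i$ letters from $u$ and $i'$ letters from $v^{-1}$. Then $z$ has $N-i'$ letters from $v$ and $i$ letters from $u^{-1}$.

We bound the two kinds of subwords separately. We have $g(x_1x_2)\ge g(x_1)g(x_2)/g(\id)$, and each generator has $m_t$-mass at least $\xi/2$. Filling in the $i$ missing letters shows that the product of $g$ over the subwords of $z'$ taken from $u$ is at most $C(2/\xi)^ig(u)$. Next, the sum of the exponents is a homomorphism on $A_J$. So any path representing a word of $n$ inverse letters has at least $n$ inverse steps, and $g$ is at most $2\xi^{9n}$ at such a word. By Ancona's inequality,
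\[
g(z')\le C(2/\xi)^{i}\xi^{9i'}g(u),\qquad g(z)\le C(2/\xi)^{i'}\xi^{9i}g(v).
\]
Consequently,
\begin{equation}\label{eq:mean}
\min(g(z),g(z'))\le g(z')^{1/4}g(z)^{3/4}\le Cg(u)^{1/4}g(v)^{3/4}.
\end{equation}

\emph{Step 4}: dependence on $t$. The $m_t$-weight of a word $W$ is $e^{t\chi(W)}$ times its $m$-weight. Let $W$ represent $v$ in $A_J$ and have length at most $1.01N$. The word $Wu^{-1}$ is trivial in $A_{J\cup\{j\}}$ but not in $A_J$. By \eqref{eq:iso}, a reduced diagram for it has exactly one $r_j$-cell, and its other cells have total perimeter at most $0.03N$. So $\chi(W)-N$ is within $0.03N$ of $\pm2N$. As $|\chi(W)|\le1.01N$, this forces $\chi(W)\le-0.97N$.

The words longer than $1.01N$ have total weight at most $2e^{-2N}\xi^N$. Therefore
\[
g_t(v)\le3e^{-0.97Nt}g_0(u),\qquad g_t(u)\le3e^{1.01Nt}g_0(u).
\]
Insert these bounds in \eqref{eq:mean}, and then use Step 2 and \eqref{eq:pairs}.
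\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:examples}]
By Lemma~\ref{lm:free}, it suffices to find $J$ such that $\Phi_J$ is not analytic at $0$. Suppose there is none.

By \eqref{eq:iso}, whether a word of length $n$ is trivial in $A_J$ depends only on the relators of length at most $2n$. Together with \eqref{eq:mass}, this shows that $J\mapsto\Phi_J(t)$ is continuous for the product topology. For $k\ge3$, let $\mathcal J_k$ be the set of $J$ such that $\Phi_J|_{(-1/k,1/k)}$ extends holomorphically to $|t|<1/k$ with modulus at most $k$. These sets are closed by Montel's theorem, and they cover the compact space of all $J$. By Baire's theorem, one of them has nonempty interior. It then contains a finite set $J$ together with $J\cup\{j\}$ for all large $j$.

The functions $D_j$ of Lemma~\ref{lm:corner} are thus holomorphic and uniformly bounded near a fixed closed disc $|z|\le r$. The functions
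\[
w_j:=N_j^{-1}\log|D_j/D_j(0)|
\]
are subharmonic there, vanish at $0$, and are uniformly bounded above. By Lemma~\ref{lm:corner} and evenness,
\[
\limsup_jw_j(t)\le-0.4|t|\qquad\text{for }t\in[-r,r].
\]
We show that this is impossible. The obstruction is the one known for fast decreasing polynomials \cite{IT}.

On the upper half-disc, consider the bounded harmonic function
\[
\Theta(z):=\frac{0.8}\pi\,\mathrm{Re}\big(-iz\log(-iz)\big).
\]
It equals $-0.4|t|$ on the real axis, and $\Theta(z)\le\frac{0.8}\pi\,\mathrm{Im}\,z\,\log|z|$. The harmonic measure of the circular arc seen from $z$ is at most $C|z|$. Bound $w_j(z)$ by its integral against harmonic measure and apply Fatou's lemma. This gives
\[
\limsup_jw_j(z)\le\frac{0.8}\pi|\mathrm{Im}\,z|\log|z|+C|z|,
\]
and the same bound holds on the lower half-disc. The right side has negative mean on a small enough circle centered at $0$. But each $w_j$ has nonnegative mean on that circle, by subharmonicity. A second application of Fatou's lemma gives a contradiction.
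\end{proof}

\end{document}
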